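# Blow-up and the critical exponent for the granular kinetic equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spatially inhomogeneous granular kinetic equation with interaction potential $|v|^\gamma/\gamma$. For $2\le\gamma<4$ and in every dimension, we prove finite-time blow-up from smooth, compactly supported data of arbitrarily small mass. This includes the original equation of Benedetto, Caglioti and Pulvirenti, where $\gamma=3$. In one dimension the range is sharp: for $\gamma\ge4$, all such data give global smooth solutions.

## 1. Introduction

Let $\gamma\ge2$ and $k(z)=|z|^{\gamma-2}$. For $x,v\in\mathbb R^d$, consider

$$
\partial_tf+v\cdot\nabla_xf+\nabla_v\cdot(F[f]f)=0,\qquad F[f](t,x,v)=\int k(v-w)(w-v)f(t,x,w)\,dw. \tag{1}
$$

A positive coupling constant can be absorbed into $f$. For $d=1$ and $\gamma=3$, this is the equation of Benedetto, Caglioti and Pulvirenti [4] for weakly inelastic particles on a line. Other exponents describe velocity-dependent restitution [13].

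Throughout, data are nonnegative, smooth and compactly supported, and $T^*$ is the lifespan of the smooth solution. The question is whether $T^*$ can be finite. Agueh and Carlier [2] call the alternative between global existence and explosion "mainly an open question". It is also the subject of [8].

### Previous results

- For $d=1$, $\gamma=3$, local classical solutions exist, and they are global under a smallness assumption [4]. Agueh [1] constructed local weak solutions in every dimension.
- For $d=1$, $\gamma\ge4$, Agueh, Carlier and Illner [3] proved a global entropy bound. This excludes concentration of mass, but does not bound $f$ or its derivatives.
- For $d=1$, $\gamma=2$, Agueh and Carlier [2] constructed global generalized solutions. They also gave an example of shock formation from data that are singular measures in velocity.
- For $d=1$, $\gamma=2$, Carrillo, Shu, Wang and Xu [8] constructed blow-up solutions of infinite mass and gave numerical evidence for finite mass. Their heuristics suggest that their mechanism gives no blow-up for $\gamma>2$.
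- Spatially homogeneous solutions are global for all $\gamma\ge2$; see [5, 8].

To my knowledge, neither blow-up nor large-data global regularity was known for any $\gamma>2$.

### New results

**Theorem 1.**

(a) Let $d\ge1$ and $2\le\gamma<4$. For every $\varepsilon>0$ there is a datum of mass less than $\varepsilon$ with $T^*<\varepsilon$.

(b) Let $d=1$ and $\gamma\ge4$. Then $T^*=\infty$ for every datum.

(c) Let $d=1$ and $\gamma\ge2$. If $T^*<\infty$, then $\|f(t)\|_\infty\to\infty$ as $t\to T^*$, and $\int_0^{T^*}\|\int f\,dv\|_\infty\,dt=\infty$.

Blow-up needs no special profile. Write $v=(v_1,v_\perp)$. Call a solution *planar* if it is even in $v_\perp$ and depends on $x$ only through $x_1$, which we then call $x$. Planar data belong to $C_c^\infty(\mathbb R\times\mathbb R^d)$, and their mass is taken over that space. For $d=1$, every solution is planar.

**Theorem 2 (a clump in a wind).** Let $2<\gamma<4$ and $\mu>0$. Let $b_0$ be a planar datum with $b_0(0,\cdot)\not\equiv0$, on whose support

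$$
v_1>0,\qquad \frac{v_1}{|v|}\int_0^{|v|}r^{2-\gamma}\,dr>\mu. \tag{2}
$$

For every $T>0$ there is $\eta>0$ with the following property. If $c_0$ is any planar datum of mass $\mu$ supported in $\{|x|\le\eta,\ |v|\le\eta\}$, then the solution with datum $b_0+c_0$ has $T^*<T$.

The second condition in (2) is automatic for $\gamma\ge3$.

**Corollary 3.** Let $d=1$ and $\gamma=3$. For every datum $f_0\not\equiv0$, every $j\in\mathbb N$ and every $\varepsilon>0$, there is a datum $b$ with $\|b\|_{W^{j,1}}+\|b\|_{W^{j,\infty}}<\varepsilon$ such that the solution starting from $f_0+b$ blows up before time $\varepsilon$.

We do not describe the first singularity beyond (c), and we do not treat $\gamma\ge4$ when $d\ge2$.

### The idea

Shvydkoy and Teolis [11], building on [7, 10], use the following principle for Euler alignment systems. Suppose the force is $s([u]-u)$, and the strength $s$ is transported by the averaged velocity: $s_t+(s[u])_x=0$. Then, whatever the average is, $u_x+s$ obeys a conservation law. Equivalently, the force is minus the derivative, along trajectories, of a spatial primitive of $s$.

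In [11] this transport law is imposed as a model. The granular force has the same form, with $s=k*_vf$, and the law holds up to a controllable error. We use this twice.

- In differentiated form, it gives the continuation criterion (c).
- In integrated form, it shows that a wind crossing a small clump is slowed by an amount that depends, to leading order, only on the mass crossed. This remains true however dense the clump becomes.

The wind therefore pushes the upstream side of the clump harder than the downstream side. In the clump's own frame this acts like one-dimensional gravity, much as in Le Sage's shadowing mechanism. Heuristically, a trapped grain of speed $R$ crosses the clump in time $R$ and loses speed $R^{\gamma-2}$. This gives $\dot R\sim-R^{\gamma-3}$, and $R$ vanishes in finite time exactly when $\gamma<4$.

We also use Bony's interaction functional [6], the entropy estimate of [3], and the Crandall–Tartar idea of combining entropy with local smallness (see [12]). Functionals of ordered pairs related to our $\Psi$ below appear in Jabin and Rey [9].

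## 2. Smooth solutions

Let $D=\partial_t+v\cdot\nabla_x+F[f]\cdot\nabla_v$ be the derivative along characteristics. Put

$$A(z)=k(z)z,\qquad \nu=d+\gamma-2,\qquad s=k*_vf.$$

Then $F[f]=-A*_vf$ and $\nabla\cdot A=\nu k$, so

$$
Df=\nu sf,\qquad \int F[f]f\,dv=0. \tag{3}
$$

We recall the standard local theory (compare [3, 4]), which also applies to planar solutions.

**Lemma 4.** Every datum has a unique maximal smooth solution. If the initial velocities satisfy $|v|\le L$, so do all later ones. If $T^*<\infty$, then $\|f(t)\|_{C^1}$ is unbounded.

*Proof.* Let $f^{n+1}$ solve the linear equation with force $F[f^n]$. The bound $|v|\le L$ is preserved, because $v\cdot F[f^n]\le0$ when $|v|\ge L$. Since $A\in C^1$, on $|v|\le L$ we have

$$\|F[f]\|_{C^j}+\|\nabla_vF[f]\|_{C^j}\le C_{L,j}\|f\|_{C^j}.$$

The iterates are therefore bounded in $C^1$ for a time depending only on $L$ and $\|f_0\|_{C^1}$. For $j\ge2$, the $C^j$ estimate is linear in the top-order norms, so all these norms are bounded on the same interval. The iterates converge in $C^0$, hence in every $C^j$.

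For uniqueness, let $q=f-\tilde f$ be the difference of two solutions. It solves the linear equation with force $F[f]$ and source $-\nabla_v\cdot(F[q]\tilde f)$. Hence

$$
\partial_t\int|q|\,dv+\nabla_x\cdot\int v|q|\,dv\le C\int|q|\,dv. \tag{4}
$$

Gronwall's inequality gives uniqueness, and shows that differences propagate with speed at most $L$. ∎

### Proof of Theorem 1(c)

Let $d=1$. Write $F=s([u]-v)$, where $s[u]=k*_v(vf)$. Convolving (1) with $k$ gives the transport law for the strength:

$$s_t+(s[u])_x=r,\qquad r=-k'*_v(Ff).$$

Since $s[u]=vs+F$, this says

$$
Ds+F_x=r+Fs_v. \tag{5}
$$

Suppose that $f$ is bounded on $[0,T^*)$ and $T^*<\infty$. As $k'\in L^1_{\rm loc}$, the functions $s,s_v,F,F_v,r$ are bounded on $|v|\le L$. Also $|s_x|\le C\|f_x\|_\infty$ there. Differentiating (3) gives

$$Df_v=-f_x-F_vf_v+\nu(sf)_v,\qquad Df_x=-F_xf_v+\nu(sf)_x.$$

The only term quadratic in $\nabla f$ is $F_xf_v$. We remove it with the kinetic analogue of $u_x+s$, namely $e=f_x-sf_v$. By (5),

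$$De=-(r+Fs_v)f_v+\nu(sf)_x-s\,Df_v.$$

Thus $|De|+|Df_v|\le C(\|e\|_\infty+\|f_v\|_\infty)$. Gronwall's inequality bounds $f$ in $C^1$, contradicting Lemma 4.

So $\|f(t)\|_\infty$ is unbounded. By (3) it is nondecreasing, so it tends to infinity. The last assertion follows from (3) and $s\le(2L)^{\gamma-2}\int f\,dv$. ∎

## 3. Global regularity: proof of Theorem 1(b)

Here $d=1$, $\gamma\ge4$, and constants depend on the datum but not on time. Let $\rho=\int f\,dv$, $j=\int vf\,dv$ and $M=\int_{-\infty}^x\rho$.

We first recall the entropy bound of [3]. Since $M_t=-j$ and $j_t=-\partial_x\int v^2f\,dv$,

$$\frac d{dt}\int jM\,dx=\frac12\iiint(v-w)^2f(x,v)f(x,w)\,dv\,dw\,dx=:P(t).$$

The functional on the left is bounded, so $\int_0^{T^*}P\,dt\le C$. Since $\gamma\ge4$,

$$\frac d{dt}\iint f\log(1+f)\le\nu\iint sf\le CP.$$

Hence $\iint f\log(1+f)\le C$. For every $\lambda>0$, an interval of length $\ell$ then carries mass at most $2L\ell\lambda+C/\log(1+\lambda)$. Fix $\ell>0$ so that every such interval, at every time, carries mass at most $\frac12(2L)^{3-\gamma}$.

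Now follow one characteristic $(X,V)$ in the support of $f$. Set

$$Q(t,z)=\int(w-V)^2f(t,X+z,w)\,dw,$$

$$I(t)=\int_0^\ell\Big(1-\frac z\ell\Big)\int(w-V)f(t,X+z,w)\,dw\,dz.$$

The equation, (3) and an integration by parts in $z$ give

$$\dot I=Q(t,0)-\frac1\ell\int_0^\ell Q\,dz-\dot V\int_0^\ell\Big(1-\frac z\ell\Big)\rho(t,X+z)\,dz.$$

We have $|\dot V|\le(2L)^{\gamma-3}Q(t,0)$ and $\int Q\,dz\le4L^2\|f_0\|_1$. By the choice of $\ell$, it follows that $\dot I\ge\frac12Q(t,0)-C$. Since $I$ is bounded,

$$\int_0^t s(\sigma,X,V)\,d\sigma\le(2L)^{\gamma-4}\int_0^tQ(\sigma,0)\,d\sigma\le C(1+t).$$

By (3), $\|f(t)\|_\infty\le e^{C(1+t)}\|f_0\|_\infty$. Part (c) gives $T^*=\infty$. ∎

## 4. The force of the wind on the clump

Sections 4 and 5 prove Theorem 2. The positive constants $C$ and $\kappa$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $d,\gamma,\mu,b_0$. In particular, they do not depend on $c_0$. All times considered are less than $T^*$.

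Write $f=b+c$, where the *wind* $b$ and the *clump* $c$ are the images of $b_0$ and $c_0$ under the characteristic flow. From now on,

$$\rho=\int c\,dv,\qquad J=\int|v|c\,dv,\qquad M=\int_{-\infty}^x\rho.$$

The continuity equation for $\rho$ gives

$$
DM=\int(v_1-w_1)c(t,x,w)\,dw. \tag{6}
$$

The function $M$ pushes the measure $c\,dx\,dv$ forward to Lebesgue measure on $[0,\mu]$.

### 4.1. Approximate invariants

Let $n(r)$ be a primitive of $r^{2-\gamma}$. On $\mathbb H=\{v_1>0\}$ define

$$N(v)=\Big(\frac{v_1}{|v|}n(|v|),\ \frac{v_\perp}{v_1}\Big).$$

This is a diffeomorphism onto an open subset of $\mathbb R^d$, and

$$
(A\cdot\nabla)N=v_1e_1,\qquad A\cdot\nabla\log|v|^\nu=\nu k. \tag{7}
$$

Let $\Sigma$ be the set of velocities in $\operatorname{supp}b_0$. By (2), the map

$$\Theta_m(v)=N^{-1}(N(v)-me_1)$$

is defined for $v$ near $\Sigma$ and $0\le m\le\mu$. It preserves the direction of $v$ and decreases its length.

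Let $\Gamma_0=\bigcup_{0\le m\le\mu}\Theta_m(\Sigma)$. Fix a compact neighbourhood $\Gamma\subset\mathbb H$ of $\Gamma_0$, and $\delta>0$ with $v_1\ge4\delta$ on $\Gamma$. Put $B=2\|b_0\|_\infty(\max_\Gamma|v|/\min_\Gamma|v|)^\nu$. Suppose that

$$
b\le B,\qquad v\in\Gamma\ \text{ on }\operatorname{supp}b,\qquad |v|\le\delta\ \text{ on }\operatorname{supp}c. \tag{8}
$$

Then, at every point with $v\in\Gamma$,

$$DM=v_1\rho+O(J),\qquad Dv=-A(v)\rho+O(1+J),\qquad Db=\big(\nu k(v)\rho+O(1+J)\big)b.$$

We have no bound on $\rho$. However, by (7), it cancels in the following combinations:

$$
|D(N(v)+Me_1)|\le C(1+J),\qquad |D(|v|^\nu b)|\le C(1+J)\,|v|^\nu b. \tag{9}
$$

**Lemma 5.** If $\eta+t\le\kappa$, then (8) holds. Moreover, clump speeds are at most $C(\eta+t)$, and wind velocities lie within $C(\eta+t)$ of $\Gamma_0$.

*Proof.* Assume (8) on $[0,t]$. Then $|F[b]|\le C$ on the clump. At a fastest clump particle, $v\cdot F[c]\le0$. So clump speeds are at most $\eta+Ct$.

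Along a wind characteristic, (6) gives $DM\ge3\delta\rho$. Thus $M$ increases by some $m\in[0,\mu]$, and

$$\int_0^tJ\le(\eta+Ct)\int_0^t\rho\le C(\eta+t).$$

By (9), $N(v(t))=N(v(0))-me_1+O(\eta+t)$, and $|v|^\nu b$ grows by a factor of at most $e^{C(\eta+t)}$. For small $\eta+t$, these bounds strictly improve (8). The lemma follows by continuity. ∎

### 4.2. The moving frame

Let $\bar x=\mu^{-1}\iint xc$ and $\bar v=\mu^{-1}\iint v_1c$. Use the coordinates $y=x-\bar x$ and $\xi=v-\bar ve_1$, keeping the names of all functions. Write $\langle\phi\rangle=\iint\phi\,c\,dy\,d\xi$. Then $\langle y\rangle=0$ and, by evenness, $\langle\xi\rangle=0$. The characteristics are

$$\dot y=\xi_1,\qquad \dot\xi=F[c]+F[b]-ae_1,\qquad a=\mu^{-1}\langle F_1[b]\rangle=O(1).$$

Fix $\theta\in(0,\frac14]$, depending only on $\gamma$, such that

$$p:=4-3\theta>\gamma.$$

Note that $3<p<4$. For small $R_0>0$, define

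$$\eta=R_0^4,\qquad R(t)=(R_0^\theta-\theta t)^{1/\theta},\qquad T_0=R_0^\theta/\theta.$$

Then $\dot R=-R^{1-\theta}$ and $R(T_0)=0$. Below, $o(1)$ denotes a quantity tending to zero with $R_0$, uniformly in $c_0$ and in $t<\min(T_0,T^*)$.

For small $R_0$, Lemma 5 applies at all these times, and $\bar x,\bar v=o(1)$. Since $a$ is bounded, (8) and (9) also hold in the moving frame, where now $J=\int|\xi|c\,d\xi$.

We will propagate the bounds

$$
|y|\le R^2\ \text{ and }\ |\xi|\le R\ \text{ on }\operatorname{supp}c,\qquad \langle|\xi|\rangle\le R^{2-\theta}. \tag{H}
$$

Let $t_0=2R_0^2/\delta$. For $t\le t_0$ we have $R\ge R_0/2$, and Lemma 5 gives

$$
|\xi|\le CR_0^2,\qquad |y|\le CR_0^4\qquad\text{on }\operatorname{supp}c. \tag{10}
$$

So (H) holds strictly up to time $t_0$.

**Proposition 6.** There is a $C^1$ function $g(t,m)$, $0\le m\le\mu$, with

$$
\int_0^\mu g\,dm=0,\qquad -C\le\partial_mg\le-\kappa,\qquad |\partial_tg|\le C, \tag{11}
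$$

and with the following property. If $t\ge t_0$ and (H) holds on $[0,t]$, then on $\operatorname{supp}c(t)$,

$$
\dot\xi=F[c]+g(t,M)e_1+E,\qquad |E|\le C(|\xi|+R^{2-\theta}). \tag{12}
$$

*Proof.* **Step 1: the incoming wind.** Let $\beta$ be the solution of (1) with datum $b_0$ alone, written in the moving frame. For small $R_0$, it exists at all times considered, and its velocities are within $o(1)$ of $\Sigma$. It is uniformly Lipschitz in $(t,y,\xi)$, because $\bar v$ and $a$ are bounded.

In the region $y<-R^2$ we have $f=b$, and initially $f=\beta$ there. Particles of $b$ and $\beta$ can only leave this region, since $\xi_1\ge4\delta>\frac d{dt}(-R^2)$. Integrating (4) over the region gives

$$b=\beta\qquad\text{for }y<-R^2.$$

**Step 2: the error during a crossing.** Write $R=R(t)$ and let $t'=t-2R^2/\delta\ge0$. For small $R_0$ we have $R(t')\le2R$.

Consider a characteristic with position $Y(\sigma)$ whose velocity stays in $\Gamma$ on some interval $[t'',t]\subset[t',t]$. Put

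$$I(\sigma)=\int_{y>Y(\sigma)}\int|\xi|c\,d\xi\,dy.$$

Symmetrization and the convexity of $|\xi|$ give $\int\frac{\xi}{|\xi|}\cdot F[c]\,c\,d\xi\le0$ at each $y$. The other forces are bounded. Therefore

$$\dot I\le\int(\xi_1-\dot Y)|\xi|\,c(\sigma,Y,\xi)\,d\xi+C\le-3\delta J(\sigma,Y)+C.$$

By (H),

$$
\int_{t''}^t\big(1+J(\sigma,Y)\big)\,d\sigma\le C\big(I(t'')+R^2\big)\le CR^{2-\theta}. \tag{13}
$$

**Step 3: the wind inside the clump.** Define $\Pi(t,N(\zeta))=|\zeta|^\nu\beta(t,0,\zeta)$, and extend $\Pi(t,\cdot)$ by zero outside $N(\mathbb H)$. This function is uniformly Lipschitz on $\mathbb R^d$. We claim that for $|y|\le R^2$ and $w\in\mathbb H$,

$$
|w|^\nu b(t,y,w)=\Pi\big(t,N(w)+M(t,y)e_1\big)+O(R^{2-\theta}), \tag{14}
$$

and that the $b$ term and the $\Pi$ term both vanish for $w\notin\Gamma$.

We may assume that one of these two terms is nonzero. Follow the characteristic through $(t,y,w)$ backward to time $t'$. We check that its velocity stays in $\Gamma$.

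If the $b$ term is nonzero, this follows from (8). If the $\Pi$ term is nonzero, then $N+Me_1$ is within $o(1)$ of $N(\Sigma)$ at time $t$. By (9) and (13), it remains so as long as the velocity is in $\Gamma$. This keeps the velocity within $o(1)$ of $\Gamma_0$, so it cannot leave $\Gamma$.

Consequently $-CR^2\le Y(t')\le-7R^2<-R(t')^2$. At that point $M=0$ and $b=\beta$. Let $\zeta$ be the velocity there. By (9) and (13),

$$N(\zeta)=N(w)+M(t,y)e_1+O(R^{2-\theta}),$$

$$|w|^\nu b(t,y,w)=|\zeta|^\nu\beta(t',Y(t'),\zeta)+O(R^{2-\theta}).$$

The Lipschitz bounds on $\beta$ and $\Pi$ now give (14).

**Step 4: the force.** On the clump, $F[b]=\int A(w)b(t,y,w)\,dw+O(|\xi|)$. Insert (14) and substitute $w=\Theta_m(\zeta)$ with $m=M(t,y)$. In polar coordinates the direction is unchanged, and $d|w|/d|\zeta|=k(w)/k(\zeta)$. Hence

$$\int_{\mathbb H} A(w)|w|^{-\nu}\,\Pi(t,N(w)+me_1)\,dw=\int\zeta\,k(\Theta_m\zeta)\,\beta(t,0,\zeta)\,d\zeta=:h(t,m)e_1.$$

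The transverse components vanish by evenness. Thus

$$F[b]=h(t,M)e_1+O(|\xi|+R^{2-\theta}).$$

We have $|\partial_th|\le C$ and

$$\partial_mh=-(\gamma-2)\int|\zeta|\,|\Theta_m\zeta|^{2\gamma-5}\beta(t,0,\zeta)\,d\zeta.$$

This lies in $[-C,-\kappa]$, because $\gamma>2$ and $\beta(t,0,\cdot)=b_0(0,\cdot)+o(1)$. Averaging over the clump and using (H) gives $a=\mu^{-1}\int_0^\mu h\,dm+O(R^{2-\theta})$. So $g=h-\mu^{-1}\int_0^\mu h\,dm$ has the stated properties. ∎

## 5. Collapse of the clump

Assume that (H) holds on $[0,t_1]$, where $t_0\le t_1<\min(T_0,T^*)$. We improve it on $[t_0,t_1]$. Pointwise estimates are understood on $\operatorname{supp}c$, and $g$ stands for $g(t,M)$. Primes refer to a second clump particle, and $\langle\cdot\rangle'$ denotes integration over that particle.

### 5.1. Energy and two correctors

**Friction.** Put $\Delta(t,y,\xi)=\int|\xi-\xi'|^\gamma c(t,y,\xi')\,d\xi'$. Symmetrizing in $(\xi,\xi')$ at fixed $y$ gives, for any vector field $U(y,\xi)$,

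$$
\langle\xi\cdot F[c]\rangle=-\tfrac12\langle\Delta\rangle,\qquad |\langle U\cdot F[c]\rangle|\le\tfrac12\operatorname{Lip}_\xi(U)\,\langle\Delta\rangle. \tag{15}
$$

The Lipschitz constant is taken on $|\xi|\le R$, uniformly in $y$.

**Energy.** Let $G(t,m)=\int_0^mg(t,m')\,dm'$, and define

$$K=\tfrac12\langle|\xi|^2\rangle,\qquad W=\int G(t,M)\,dy=-\langle yg\rangle.$$

By (11), $G\asymp m(\mu-m)$ and $|\partial_tG|\le CG$. Also $\int M(\mu-M)\,dy=\frac12\langle\langle|y-y'|\rangle'\rangle$ and $\langle y\rangle=0$. Hence $W\asymp\langle|y|\rangle$. From (12) and $M_t=-\int\xi_1c\,d\xi$, we get

$$
\dot K=-\tfrac12\langle\Delta\rangle+\langle\xi_1g\rangle+O(K+R^{4-2\theta}),\qquad \dot W=-\langle\xi_1g\rangle+O(W). \tag{16}
$$

**The corrector for velocities.** Let $\varphi(z)=z_1|z|^{p-2}$. Then $\partial_1\varphi\ge|z|^{p-2}$, and $|\nabla^j\varphi|\le C|z|^{p-1-j}$ for $j\le2$. Define

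$$\Psi(t,y,\xi)=\langle\operatorname{sgn}(y-y')\,\varphi(\xi-\xi')\rangle',\qquad S(t,y,\xi)=\langle|M-M'|\,|\xi-\xi'|^2\rangle'.$$

Since $p-1\ge2+\theta$ and $p>3$, for all $|\xi|\le R$ we have

$$
|\Psi|\le CR^{2+\theta},\qquad |\nabla_\xi^2\Psi|=o(1),\qquad |\langle\Psi\rangle|=o(1)K. \tag{17}
$$

**Lemma 7.** We have

$$
D\Psi\le\nabla_\xi\Psi\cdot F[c]+o(1)\big(\Delta+\langle\Delta\rangle\big)-\kappa R^{-3\theta}S+C\big(|\xi|^2+K+R^{4-2\theta}\big), \tag{18}
$$

$$
S\ge\kappa|\xi|^2-CK,\qquad \langle S\rangle\ge\kappa K. \tag{19}
$$

*Proof.* Split the $y'$ integral at $y$ and use the equation for $c$. This gives

$$D\Psi=2\int(\xi_1-\xi_1')\varphi(\xi-\xi')\,c(t,y,\xi')\,d\xi'+\big\langle\operatorname{sgn}(y-y')\nabla\varphi(\xi-\xi')\cdot(\dot\xi-\dot\xi')\big\rangle'.$$

The first term is at most $2(2R)^{p-\gamma}\Delta=o(1)\Delta$. In the second term, insert (12) for both particles. There are four contributions.

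1. Friction on the unprimed particle gives $\nabla_\xi\Psi\cdot F[c]$.
2. Friction on the primed particle gives at most $CR^{p-3}\langle\Delta\rangle$, by (15).
3. By (11), $\operatorname{sgn}(y-y')\,(g(t,M)-g(t,M'))\le-\kappa|M-M'|$. Also $\partial_1\varphi(\xi-\xi')\ge(2R)^{-3\theta}|\xi-\xi'|^2$. So $g$ contributes at most $-\kappa R^{-3\theta}S$.
4. Since $|\nabla\varphi(\xi-\xi')|\le C(|\xi|+|\xi'|)$, the errors $E,E'$ contribute at most $C(|\xi|^2+K+R^{4-2\theta})$.

This proves (18).

The first bound in (19) follows from $|\xi-\xi'|^2\ge\frac12|\xi|^2-|\xi'|^2$ and $\langle|M-M'|\rangle'\ge\mu^2/4$.

For the second, fix two clump particles, labelled $\alpha$ and $\tilde\alpha$. The particles with $|M'-M_\alpha|\ge\mu/8$ and $|M'-M_{\tilde\alpha}|\ge\mu/8$ have total mass at least $\mu/2$. Integrate the inequality $|\xi_\alpha-\xi_{\tilde\alpha}|^2\le2|\xi_\alpha-\xi'|^2+2|\xi_{\tilde\alpha}-\xi'|^2$ over them to get

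$$|\xi_\alpha-\xi_{\tilde\alpha}|^2\le32\mu^{-2}(S_\alpha+S_{\tilde\alpha}).$$

Now integrate over both particles and use $\langle\xi\rangle=0$. ∎

**The corrector for positions.** Put $\omega=R^{-2\theta}$, so that $\dot\omega=2\theta R^{-3\theta}$. Since $|\xi|+|E|\le CR$,

$$
D(\omega y\xi_1)\le\omega\big(yF_1[c]+|\xi|^2+yg+o(1)|y|\big). \tag{20}
$$

### 5.2. Decay of the averages

Define

$$\mathcal L=K+W+\langle\Psi\rangle+\omega\langle y\xi_1\rangle.$$

By (17) and $\omega R=o(1)$, we have $\mathcal L=(1+o(1))(K+W)$.

Integrate (18) and (20) over the clump and add (16). By (15) and (17), $\langle yF_1[c]\rangle=0$ and $\langle\nabla_\xi\Psi\cdot F[c]\rangle=o(1)\langle\Delta\rangle$. Using (19), we obtain

$$\dot{\mathcal L}\le-\big(\tfrac12-o(1)\big)\langle\Delta\rangle-\big(\kappa R^{-3\theta}-2\omega-C\big)K-\big((1-o(1))\omega-C\big)W+CR^{4-2\theta}.$$

For small $R_0$, this implies

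$$\dot{\mathcal L}\le-\tfrac14R^{-2\theta}\mathcal L+CR^{4-2\theta}.$$

By (10), $\mathcal L(t_0)\le CR_0^4<R(t_0)^{4-\theta}$. At a first time with $\mathcal L=R^{4-\theta}$, we would have

$$\dot{\mathcal L}\le-\tfrac14R^{4-3\theta}+CR^{4-2\theta}<-(4-\theta)R^{4-2\theta}=\frac d{dt}R^{4-\theta},$$

which is impossible. Hence, on $[t_0,t_1]$,

$$
K+\langle|y|\rangle\le CR^{4-\theta},\qquad \langle|\xi|\rangle\le CR^{2-\theta/2}=o(1)R^{2-\theta}. \tag{21}
$$

This strictly improves the last bound in (H).

### 5.3. Shrinking of the support

Let

$$\Phi(t,y)=-\int_0^yg(t,M(t,z))\,dz.$$

This function is convex in $y$ and vanishes at $y=0$, so $yg=-y\Phi_y\le-\Phi$.

By (11), $-g(t,m)\ge\kappa-C(\mu-m)$ and $g(t,m)\ge\kappa-Cm$. Moreover,

$$\int_0^\infty(\mu-M)\,dz+\int_{-\infty}^0M\,dz=\langle|y|\rangle,\qquad \int|M_t|\,dz\le\langle|\xi|\rangle.$$

It follows that

$$
\kappa|y|-C\langle|y|\rangle\le\Phi\le C|y|,\qquad |\Phi_t|\le C\big(|y|+\langle|\xi|\rangle\big)\le CR^{2-\theta}. \tag{22}
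$$

Define the corrected energy of a single particle by

$$\Lambda=\tfrac12|\xi|^2+\Phi+\Psi+\omega y\xi_1+K.$$

By (17), (21) and (22),

$$
\kappa(|\xi|^2+|y|)-CR^{2+\theta}\le\Lambda\le C(|\xi|^2+|y|)+CR^{2+\theta}. \tag{23}
$$

From (12), (16) and (22),

$$D\big(\tfrac12|\xi|^2+\Phi\big)=\xi\cdot F[c]+O(R^{2-\theta}),\qquad \dot K\le-\tfrac12\langle\Delta\rangle+CR^{2-\theta}.$$

Add (18) and (20). The term $\dot K$ absorbs $o(1)\langle\Delta\rangle$. The pointwise bound in (19) absorbs $\omega|\xi|^2$. Finally, $R^{-3\theta}K+\omega\langle|y|\rangle\le CR^{2-\theta}$ by (21). We obtain

$$
D\Lambda\le\nabla_\xi\Lambda\cdot F[c]+o(1)\Delta-\kappa R^{-2\theta}(|\xi|^2+|y|)+CR^{2-\theta}. \tag{24}
$$

We claim that $\Lambda<R^{2+\theta/2}$ on $\operatorname{supp}c$ throughout $[t_0,t_1]$. This holds at $t_0$ by (10) and (23). If it fails later, there is a first time and a clump characteristic $(y,\xi)$ at which equality holds. At that time, $(y,\xi)$ maximizes $\Lambda$ on $\operatorname{supp}c$.

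By (17), $\nabla_\xi^2\Lambda\ge\frac12\,\mathrm{Id}$ on the ball $|\xi|\le R$. So whenever $c(t,y,\xi')>0$,

$$0\ge\Lambda(y,\xi')-\Lambda(y,\xi)\ge\nabla_\xi\Lambda\cdot(\xi'-\xi)+\tfrac14|\xi'-\xi|^2.$$

Multiply by $k(\xi-\xi')c(t,y,\xi')$ and integrate in $\xi'$. This gives

$$\nabla_\xi\Lambda\cdot F[c]\le-\tfrac14\Delta.$$

Thus the first two terms on the right of (24) have a nonpositive sum. By (23), we also have $|\xi|^2+|y|\ge\kappa R^{2+\theta/2}$ at this point. Therefore

$$D\Lambda\le-\kappa R^{2-3\theta/2}+CR^{2-\theta}<-\big(2+\tfrac\theta2\big)R^{2-\theta/2}=\frac d{dt}R^{2+\theta/2}.$$

This is impossible at a first contact, so the claim holds. By (23),

$$
|\xi|^2+|y|\le CR^{2+\theta/2}=o(1)R^2\qquad\text{on }\operatorname{supp}c. \tag{25}
$$

### 5.4. End of the proof of Theorem 2

Choose $R_0$ small enough for all the estimates above, and so that $T_0<T$. The bounds (21) and (25) strictly improve (H). By continuity, (H) holds for all $t<\min(T_0,T^*)$. Since $c\le f$, at these times

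$$\mu\le C\|f(t)\|_\infty R(t)^{2+d}.$$

If $T^*>T_0$, the right side tends to zero as $t\to T_0$, a contradiction. Hence $T^*\le T_0<T$. ∎

## 6. Proofs of Theorem 1(a) and Corollary 3

**Planar solutions, $2<\gamma<4$.** Fix a planar datum $b_0$ supported in $v_1>0$, with $b_0(0,\cdot)\not\equiv0$. Multiply it by a small constant and take $\mu$ small, so that (2) holds. Theorem 2 gives planar solutions with arbitrarily small mass and lifespan, and with velocities in a fixed ball $|v|\le L$.

**Planar solutions, $\gamma=2$.** Let $\mu\le1$ be the total mass, and let $M$ be the cumulative mass of $f$. Here $\psi=v_1+M-\mu/2$ is exactly constant along characteristics, as observed in [2]. Take

$$f_0=\rho_0(x)\,\chi\big(v-(\tfrac\mu2-M_0(x))e_1\big),$$

where $\rho_0\in C_c^\infty(\mathbb R)$ is nonnegative with mass $\mu$ and cumulative mass $M_0$, and $\chi$ is a smooth radial probability density supported in $|v|\le\mu/6$. Then $|\psi|\le\mu/6$ on $\operatorname{supp}f$, and

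$$\frac d{dt}\int M(\mu-M)\,dx=\iint(2M-\mu)\psi f-\frac12\iint(2M-\mu)^2f\le\frac{\mu^3}{12}-\frac{\mu^3}6.$$

The differentiated integral is nonnegative, so $T^*\le12\mu^{-3}\int M_0(\mu-M_0)\,dx$. This is as small as we wish if $\rho_0$ is concentrated enough.

**Compact support for $d\ge2$.** Take one of these planar solutions $f$, with $T^*<1$. Multiply its datum by a fixed nonnegative cutoff in $x_\perp$ that equals one for $|x_\perp|\le L+1$. By (4), the new solution agrees with $f$ on $|x_\perp|\le1$ while both exist. The $C^1$ norm of $f$ is unbounded there by Lemma 4, so the new lifespan is at most $T^*$. The new mass is a fixed multiple of the planar mass. This proves Theorem 1(a). ∎

**Proof of Corollary 3.** For $d=1$ and $\gamma=3$, the map $f\mapsto\lambda^2f(t,\lambda x,\lambda v)$ preserves solutions, mass and lifespan.

Choose $b_0$ as in Theorem 2, with $\|b_0\|_{W^{j,1}}+\|b_0\|_{W^{j,\infty}}<\varepsilon$. Take $\mu=\|f_0\|_1$ and $T=\varepsilon$. For small $\lambda\le1$, the theorem applies to $c_0=\lambda^{-2}f_0(x/\lambda,v/\lambda)$. Rescaling $b_0+c_0$ gives the datum $f_0+b$, where $b=\lambda^2b_0(\lambda x,\lambda v)$. The two norms of $b$ are no larger than those of $b_0$. ∎
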